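# The moduli space of four-convex embedded spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for $n\ge 6$ and $4\le k\le n$ the moduli space of $k$-convex embedded $n$-spheres in $\mathbb R^{n+1}$ is weakly homotopy equivalent to the moduli space of all embedded $n$-spheres. The main step removes all critical points of index greater than three from a family of functions on a ball, for any number of parameters. This also extends the concordance stable range of the $n$-disc from about $n/3$ to $n-6$.

## 1. Introduction

The moduli space of embedded spheres
$$\mathcal M_n=\mathrm{Emb}(S^n,\mathbb R^{n+1})/\mathrm{Diff}(S^n)$$
is contractible for $n=1$ by Smale [19] and for $n=2$ by Hatcher [11]. In high dimensions it is complicated. For $n\ge6$ every embedded sphere bounds a smooth ball, and $\mathcal M_n$ is a classifying space for the concordance group $C(D^n)$. By Igusa [12] and Waldhausen–Jahren–Rognes [21], its homotopy groups are given by algebraic $K$-theory,
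$$\pi_i(\mathcal M_n)\cong\pi_{i+1}\mathrm{Wh}^{\mathrm{Diff}}(\ast),$$
for $i$ up to about $n/3$.

A hypersurface is *$k$-convex* if the sum of its $k$ smallest principal curvatures is positive. This gives a filtration
$$\mathcal M_n^{1\text{-conv}}\subset\mathcal M_n^{2\text{-conv}}\subset\dots\subset\mathcal M_n^{n\text{-conv}}\subset\mathcal M_n .$$
The first stage is contractible. Buzano, Haslhofer and Hershkovits [2] proved that the second is path-connected, and conjectured that it is contractible. Behind their conjecture lies the question of how much of the topology of $\mathcal M_n$ a curvature condition can exclude. One might expect the topology to appear gradually as $k$ grows. We show that all of it is present at the fourth stage.

**Main Theorem.** *For $n\ge6$ and $4\le k\le n$, the inclusion $\mathcal M_n^{k\text{-conv}}\to\mathcal M_n$ is a weak homotopy equivalence.*

In particular, every compact family of embedded spheres can be deformed into a family of $4$-convex ones.

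The proof rests on a theorem about functions. Let $\mathcal F_m$ be the space of smooth functions on $D^N$ that equal $1$ on the boundary, are regular there, are less than $1$ inside, and have at least $N-m$ positive Hessian eigenvalues at each critical point.

**Theorem 1.1** (Index three). *For $N\ge7$ and $m\ge3$, the space $\mathcal F_m$ is weakly contractible.*

This has a consequence for $\mathcal M_n$ itself. Multiplying the enclosed ball by an interval defines the stabilization map $\sigma:\mathcal M_n\to\mathcal M_{n+1}$.

**Theorem 1.2** (Stability). *For $n\ge6$ the map $\sigma$ is $(n-5)$-connected. Hence, for $4\le k\le n$ and $i\le n-6$,*
$$\pi_i(\mathcal M_n^{k\text{-conv}})\cong\pi_i(\mathcal M_n)\cong\pi_{i+1}\mathrm{Wh}^{\mathrm{Diff}}(\ast).$$

For example, by [17] the space of $4$-convex spheres has $\pi_2=\mathbb Z/2$ for $n\ge8$ and $\pi_4=\mathbb Z$ for $n\ge10$. A stable range of slope one was known rationally, where that slope is optimal, by Krannich [13] and Krannich–Randal-Williams [14]. The best integral range we are aware of is Igusa's.

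We do not treat $k=3$. That case meets the Andrews–Curtis problem already for $\pi_0$, since generic paths in $\mathcal F_2$ give stable Andrews–Curtis moves between presentations of the trivial group.

The link between $k$-convexity and handles of index less than $k$ is due to Lawson–Michelsohn [15] and Sha [18], and Theorem 4.1 below is a parametric form of their constructions. Results on moduli spaces have come from geometric flows [1, 2, 3]. Mean curvature flow is now also known to have only finitely many singularities for generic mean convex initial data [6]. Our proof uses no flow.

Let us describe the proof of Theorem 1.1. For a single function, a superfluous handle of index $m$ can be traded for one of index $m-2$, as in the work of Smale and Wall [16, 22]. The trade requires an auxiliary disc, which we call a membrane. In families there are obstructions to choosing it continuously, and the classical parametric results [4, 12] restrict the number of parameters.

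We borrow from the study of cobordism categories [7] the idea of making several disjoint choices at once. A regularized maximum interpolates between them. However, membranes may have codimension three, so general position cannot make them disjoint. We apply the multiple disjunction theorem of Goodwillie–Klein [10] inside each level set instead. Its estimate is sufficient exactly when $m\ge4$.

Sections 2 and 3 collect tools. Section 4 converts index bounds into curvature conditions. Section 5 puts the critical points of top index into normal form, and Section 6 removes them using membranes. Sections 7 and 8 construct the membranes and prove Theorem 1.1. Section 9 proves stability, and Section 10 proves the main theorem.

## 2. Basic notions, critical levels and families

Throughout, $N=n+1\ge7$, $W=D^N$, and $Z=D^q$ is the parameter space. Families are smooth in the parameter, as can be arranged by approximation. The *index* of a critical point is the number of **nonpositive** eigenvalues of the Hessian. It is upper semicontinuous, so $\mathcal F_m$ is open in the convex set $\mathcal F_N$.

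Call a function *tame* if it has finitely many critical points. Critical points that are not algebraically isolated have infinite codimension [20]. By transversality, every family therefore becomes tame after a small perturbation. The perturbation may vanish near any closed set where all critical points are already algebraically isolated.

Let $f\in\mathcal F_m$ be tame and let $t$ be a critical value. For small $\delta>0$ put $W_\pm=\{f\le t\pm\delta\}$ and $L=\partial W_-$. Each critical point at level $t$ has a chart in which
$$f=t+|x|^2+g(y),\qquad x\in\mathbb R^{N-m},\ y\in\mathbb R^m. \tag{2.1}$$
We use the gradient flow of a metric that is Euclidean in these charts. The *attaching set* $A\subset L$ is the compact set of points flowing into these critical points. It lies in the $(m-1)$-manifold $L\cap\{x=0\}$. So it has arbitrarily small neighborhoods $T=Y^{m-1}\times D^{N-m}$, built from handles of index at most $m-1$. The flow identifies
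$$\{t-\delta\le f\le t\}\setminus\mathrm{Crit}f\;\cong\;(L\times[t-\delta,t])\setminus(A\times\{t\}). \tag{2.2}$$

Near a compact set of regular points of $f_z$, a small motion along gradient lines turns $f_z$ into any nearby $f_{z'}$. We use this to *transport* constructions to nearby parameters.

**Lemma 2.3** (Disjoint choices). *Let $Z_0\subset Z$ be a compact polyhedron. Suppose that over each parameter we have a class of objects with a symmetric relation of disjointness. Assume that objects extend to local families and that disjointness is an open condition. Assume also that, given finitely many objects over $z\in Z_0$, there is another disjoint from all of them.*

*Then there are finitely many families, pairwise disjoint where both are defined, over closed sets ("patches") whose interiors cover $Z_0$. They can be chosen disjoint from finitely many prescribed families over closed sets.*

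*Proof.* Induct on $\dim Z_0$. Triangulate so finely that a neighborhood of each top-dimensional simplex carries a family disjoint from the prescribed ones. Add these families to the prescribed ones and apply the induction hypothesis to the codimension one skeleton. This covers a neighborhood of the skeleton. Now shrink each top-dimensional simplex slightly into its interior. ∎

**Lemma 2.4** ([8, Prop. 2.6]). *Let $E$ be an open subset of the total space of a Serre fibration over $Z=D^q$. If the fibers of $E\to Z$ are $(q-1)$-connected, then this map is $q$-connected.*

In that situation a section over $\partial Z$ extends to a map $Z\to E$. We regard the extension as a section, after pulling back our family along $Z\to E\to Z$. This does not change the homotopy class of the family relative to $\partial Z$.

## 3. Regularized maxima and lowering

This section provides two ways of changing a function. The first is standard in complex analysis, see [5].

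Fix a smooth function $\kappa$ that vanishes on $(-\infty,-1]$ and satisfies $\kappa(0)=1$ and $\kappa''\ge\kappa'>0$ on $(-1,\infty)$. For instance, let $\kappa'(s)$ be a multiple of $e^{s-1/(s+1)}$. For $\eta>0$, define $M=\max_\eta(f_a)$ by
$$\sum_a\kappa\big((f_a-M)/\eta\big)=1 .$$
Then $\max f_a\le M\le\max f_a+\eta$. Entries lying at least $\eta$ below the maximum are ignored, and $M=f_a$ where all other entries are ignored. So an entry may be defined on a smaller domain, provided it lies below the maximum near the boundary of that domain.

Differentiating gives convex weights $\mu_a$, proportional to $\kappa'((f_a-M)/\eta)$, with
$$dM=\sum\mu_a\,df_a,\qquad \nabla^2M\ge\sum\mu_a\big(\nabla^2f_a+\eta^{-1}(df_a-dM)^2\big). \tag{3.1}$$

A function $f$ is *$k$-convex* at a point if $\operatorname{tr}_\Pi\nabla^2f>0$ for all $k$-planes $\Pi\subset\ker df$. At a regular point this says that the level set is $k$-convex. At a critical point it forces the index to be less than $k$.

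A collection $(f_a)$ is *$l$-positive* at $p$ if the following holds. Whenever convex weights on the entries that are maximal at $p$ satisfy $\sum\mu_a\,df_a(p)=0$, the form $\sum\mu_a(\nabla^2f_a+\lambda\,df_a^2)$ has at least $l$ positive eigenvalues for some $\lambda$.

**Lemma 3.2.** *On a compact set of points and parameters, the following hold for small $\eta$.*

1. *If each entry is $k$-convex wherever it is maximal, then $M$ is $k$-convex.*
2. *If the collection is $l$-positive, then all critical points of $M$ have index at most $N-l$.*

*Proof.* Where $f_a$ is $k$-convex, $\nabla^2f_a+\lambda\,df_a^2$ has positive trace on every $k$-plane for large $\lambda$. If either assertion failed along a sequence $\eta\to0$, we could pass to limits of the points, weights and planes, contradicting (3.1). ∎

**Remark 3.3** (Product form). Suppose that near $p$ every entry has the form $c_a|x|^2+g_a(y)$, with $c_a>0$ and $x\in\mathbb R^j$. Then the collection is $j$-positive at $p$.

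It is $(j+1)$-positive if at most one maximal entry is critical at $p$, and that entry has index less than $N-j$ there. Indeed, a convex combination can only be critical where $x=0$. If some entry with $\mu_a>0$ has $dg_a\ne0$, then $\lambda\,dg_a^2$ supplies the extra direction.

We will often have a family $f$ and further entries $\Psi_i$ over patches. To *switch on* the $\Psi_i$ means to follow the homotopy
$$\max\nolimits_\eta\big(f,\ \Psi_i-C(1-\tau\beta_i(z))\big),\qquad 0\le\tau\le1 .$$
Here $C$ is large, and $\beta_i$ is a cutoff supported in the $i$th patch and equal to $1$ on a slightly smaller one.

**Lemma 3.4** (Lowering). *Let $K\subset W$ be an $i$-manifold with a tubular neighborhood $K\times D^{N-i}$, with coordinates $(w,v)$. Let $u\ge0$ be a function on $K$ whose support is compact and consists of regular points of $f$. Let $\chi(0)=1$, $\chi'<0$ on $[0,1)$, and $\chi=0$ on $[1,\infty)$. For small $\rho$, the new critical points of*
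$$f-u(w)\chi(|v|^2/\rho^2)$$
*have index at most $i+1$. This holds uniformly in compact families.*

*Proof.* Put $b=-2u\chi'/\rho^2$. At a critical point we have $\nabla_vf=-bv$ and $\nabla_wf=\chi\nabla u$. On normal directions perpendicular to $v$ the Hessian is $\nabla^2f+b$. So it suffices to show that $b\to\infty$ as $\rho\to0$.

If $b$ stays bounded, then $\nabla_vf\to0$ and $u\chi'\to0$. Since $u\ge0$, the latter gives $\chi\nabla u\to0$. In the limit we find a critical point of $f$ in the support of $u$, a contradiction. ∎

## 4. Making level sets $k$-convex

This section contains the geometric part of the argument.

**Theorem 4.1.** *Let $2\le k\le n$ and let $f\in\mathcal F_{k-1}$ be tame. Let $\mathcal G(f)$ be the set of embeddings $W\to\mathbb R^N$ for which $f$ is $k$-convex in the induced metric. Then $\mathcal G(f)\to\mathrm{Emb}(W,\mathbb R^N)$ is a weak equivalence.*

*Proof.* We prove the same statement for each regular sublevel set, starting with the empty one. Increasing reparametrizations of $f$ preserve $k$-convexity, so we only have to cross a critical value, say $0$.

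Consider a disc of embeddings of $\{f\le\delta\}$ such that $f$ is $k$-convex for the boundary parameters. By induction and isotopy extension, we may assume that $f$ is $k$-convex on $\{f\le-\delta\}$ for all parameters. The number $\delta$ depends only on $f$ and is fixed in Step 1. The constants $c,C$ below are uniform over the induced metrics.

*Step 1: A radius function.* At each critical point of value $0$ use (2.1) with $y\in\mathbb R^{k-1}$. Choose a small sphere $|y|=\rho$ transverse to $\{g=0\}$. Let $\varphi(|y|)$ be smooth, zero inside this sphere and positive outside. Put
$$r^2=|x|^2+\varphi^4 .$$
For small $r_0$ and $\delta$, the set $\{r\le2r_0,\ |f|\le4\delta\}$ is compact in the chart. On it, away from the critical point,
$$df+b\,d(r^2)\ne0\qquad\text{for all }b\ge0. \tag{4.2}$$
This is clear if $x\ne0$ or $\varphi=0$, and otherwise it follows from transversality. Our functions of $r$ will be constant for $r\ge2r_0$, so they extend over $\{|f|\le4\delta\}$.

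Where $r>0$ we have $\nabla^2r\ge\omega/r-C$, with $\omega=|dx|^2+d(\varphi^2)^2-dr^2\ge0$. We claim that for small $r$, any $p>0$, and any $k$-plane $\Pi\subset\ker(df+p\,dr)$,
$$\operatorname{tr}_\Pi\omega\ge c,\qquad \operatorname{tr}_\Pi dr^2\le C\min(1,p^{-2}). \tag{4.3}$$
The second bound holds because $p\,dr=-df$ on $\Pi$.

For the first, work in the Euclidean metric of the chart. Let $V$ be a $k$-plane containing the $y$-directions and the vector $x$. The nonzero vector dual to $df+p\,dr$ lies in $V$ and is perpendicular to $\Pi$. So $\Pi$ contains a unit vector perpendicular to $V$, and $\omega$ equals $1$ on it.

*Step 2: A logarithmic well.* Let $\zeta$ decrease from $1$ on $[0,r_0]$ to $0$ on $[2r_0,\infty)$. Set
$$F=f+u(r),\qquad u=\zeta(r)\big(\varepsilon(r^{1-\gamma}-1)+\varepsilon'\log r\big).$$
We choose $\gamma$ and $r_0$ small, then $\varepsilon$, then $\varepsilon'$. Note that $u\le0$ and $u'\ge0$.

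For $r\le r_0$ write $p=u'=p_1+p_2$, with $p_1=(1-\gamma)\varepsilon r^{-\gamma}$ and $p_2=\varepsilon'/r$. For $\Pi\subset\ker dF$, (4.3) gives
$$\operatorname{tr}_\Pi\nabla^2u\ \ge\ \frac{cp}r-Cp-C\min(1,p^{-2})\frac{\gamma p_1+p_2}{r}\ \ge\ \frac{cp}{2r}.$$
The last inequality follows from the smallness of $\gamma$ and $r_0$ when $p_2\le\gamma p_1$. Otherwise, for small $\varepsilon'$, the radius $r$ is so small that $p$ is as large as we wish.

Thus $F$ is $k$-convex where $p/r$ exceeds a fixed constant $C_1$. This includes a set $\{0<r\le r_1\}$ with $r_1$ independent of $\varepsilon'$. Where $p/r\le C_1$ we have $p^2\le C_1(\varepsilon+\varepsilon')$, so $dF$ is close to $df$. For $r\ge r_0$ the function $u$ is $C^2$-small. Hence $F$ is also $k$-convex wherever $r>0$ and we assumed that $f$ is.

*Step 3: The deformation.* Let $\chi$ increase from $0$ on $(-\infty,-2\delta]$ to $1$ on $[-\delta,\infty)$. Let $\xi(r)$ be nondecreasing, equal to $r^2$ near $0$, and constant for $r\ge r_0$. Put
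$$G_\Lambda=f+\Lambda\chi(f)\xi(r).$$
Along $\{r=0\}$ we have $dG_\Lambda=df$ and $\nabla^2G_\Lambda=\nabla^2f+2\Lambda\chi|dx|^2$. So for large $\Lambda_0$ and small $r_2$, the function $G_{\Lambda_0}$ is $k$-convex on $\{r\le r_2,\ f\le\delta\}$. For boundary parameters the same holds for all $\Lambda\in[0,\Lambda_0]$.

Now consider
$$M=\max\nolimits_\eta\big(G_\Lambda,\ \delta+6(F-a)\big).$$
The second entry is ignored near $\{r=0\}$ and for $f\le-4\delta$. Start at $(a,\Lambda)=(2\delta,0)$, where $M=f$. Decrease $a$ to $-3\delta$, and then increase $\Lambda$ to $\Lambda_0$.

When $a=-3\delta$, a point of $\{M\le\delta\}$ with $f\ge-2\delta$ has $u\le-\delta$. For small $\varepsilon'$ this forces $r\le\min(r_1,r_2)$. By Lemma 3.2, $M$ is therefore $k$-convex on $\{M\le\delta\}$ at the end of the path. For boundary parameters it is $k$-convex there throughout.

By (4.2) the path $M_\tau$ creates no critical points. Near those of value $0$ it equals $(1+\Lambda)|x|^2+g(y)$, and near the lower ones it equals $f$. So there are vector fields $X_\tau$ with $X_\tau M_\tau=-\partial_\tau M_\tau$, obtained by patching multiples of $x\partial_x$ and of the gradient. They integrate to embeddings $h_\tau$ of $\{f\le\delta\}$ into itself with $M_\tau\circ h_\tau=f$. Precomposing our family with $h_\tau$ gives the required homotopy of pairs. ∎

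## 5. Peaks

In Sections 5–8 we fix $4\le m\le N$ and put
$$j=N-m,\qquad d=m-1\ge3 .$$
We consider a family $f_z\in\mathcal F_m$ with $f_z\in\mathcal F_d$ for $z\in\partial Z$. Our aim is to deform it into $\mathcal F_d$. All deformations stay in $\mathcal F_m$ and are fixed near $\partial Z$.

**Definition 5.1** (Peak). A *peak* consists of a compact smooth domain $Z_0\subset\operatorname{int}Z$ and a family of charts, defined for $z$ near $Z_0$ and centered at $c=c(z)$, in which
$$f=f(c)+|x|^2-|y'|^2+\phi_z(y_m),\qquad x\in\mathbb R^j,\ y'\in\mathbb R^{d}.$$
For $z\in Z_0$, the function $\phi_z$ has a nondegenerate maximum or a cubic critical point at $0$. The charts contain no other critical points of index $m$.

**Proposition 5.2.** *The family can be deformed so that its critical points of index $m$ are the centers of finitely many disjoint peaks.*

*Proof.* Make the family tame. Let $B\subset Z\times W$ be the compact set of critical points of index $m$.

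*Step 1: A common splitting.* The positive eigenspaces form a $j$-plane field along $B$. Approximate it by a smooth field $E^+$ near $B$. Near $B$, the equation $df|_{E^+}=0$ defines a family $\Sigma$ of $m$-manifolds transverse to $E^+$. The affine discs tangent to $E^+$ along $\Sigma$ form a tubular neighborhood. By the parametrized Morse lemma,
$$f=g+Q\qquad\text{on }\{Q\le3h\}$$
for some small $h>0$. Here $g$ is pulled back from $\Sigma$, and $Q=|x|^2$ in local fiber coordinates. Cover $B$ by the interiors of finitely many product charts $Z_\beta\times R_\beta\subset\Sigma$, where $R_\beta$ is a closed ball and $g$ oscillates by less than $h/100$.

*Step 2: Creating peaks.* For each $\beta$, use Lemma 2.3 to choose families of regular points of $g$ inside $R_\beta$, over patches covering $Z_\beta$. Make all these points distinct.

In disjoint small balls around them, create cancelling pairs of critical points of $g$, of indices $m-1$ and $m$. Use the standard birth, with local form $-|y'|^2+y_m^3-sy_m$ [4]. Then raise the new maximum above $\sup_{R_\beta}g$, changing the function near the maximum only by a constant. Cut these deformations off at the edges of the patches. The parameter $s$ can be slowed down at $0$ so that the maximum moves smoothly.

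The result $g'$ satisfies $|g'-g|<h/10$. Put
$$f'=f+\chi(Q/h)(g'-g),$$
where $\chi=1$ near $0$, $\chi=0$ on $[2,\infty)$ and $|\chi'|\le1$. Then $f'$ is increasing in $Q$. Its critical points of index $m$ are those in $B$ and the centers of the new peaks.

*Step 3: Removing $B$.* Let $(z,p)\in B$. Some $R_\beta$ contains both $p$ and the center $c$ of a peak with $g'(c)>g'(p)$. Choose a ball in $R_\beta$ containing $p$, $c$ and no other center. Using it, choose a function $\psi$ on $R_\beta$ whose only critical point is a maximum at $c$, such that
$$g'(p)<\psi(p)<\psi(c)<g'(c),$$
and such that $\psi<g-h$ on $\partial R_\beta$ and at the other centers.

The function $\Psi=\psi+Q/2$ lies below $f'$ on the boundary of $R_\beta\times\{Q\le3h\}$, at its own critical point, and at all centers. It exceeds $f'$ at $p$. These conditions persist for nearby parameters.

Choose finitely many such functions so that each point of $B$ is exceeded by one of them, and switch them on. All entries increase with $Q$, and near $\Sigma$ they are in product form. By Remark 3.3 and Lemma 3.2, the homotopy stays in $\mathcal F_m$, and at its end only the centers have index $m$. Near the centers nothing has changed. ∎

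## 6. Membranes

We remove the peaks one at a time. Fix one, and measure values of $f$ from $f(c)$, so that $f(c)=0$. Our modifications will leave neighborhoods of the other centers unchanged.

A *model* is a function $F=|x|^2+b(s)$ on the half-space $\mathbb R^j\times[0,\infty)$ with the following properties. Near $0$ we have $b=-s^2$. The only other critical point of $b$ is a nondegenerate minimum at $s=1$, and $b>0$ for large $s$. Thus $D_F=\{F\le0\}$ is a $(j+1)$-disc with a conical point at the origin.

**Definition 6.1** (Membrane). A *membrane* is the germ along $D_F$ of an embedding $e$ of the half-space into $W$ such that:

1. $f\circ e=F$;
2. near the origin, $e(x,s)=(x,s\theta)$ for some unit vector $\theta$ in $y'$-space;
3. $e(D_F)\setminus\{c\}$ contains no critical point of $f$.

Two membranes are *disjoint* if their discs meet only in $c$. A *system* is a finite collection of pairwise disjoint families of membranes, over patches whose interiors cover $Z_0$.

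Membranes extend to nearby parameters, by matching the charts at $c$ and then transporting. The direction $\theta$ can be changed by rotating $y'$ through an angle that depends on the distance from $c$, which preserves $f$.

**Proposition 6.2** (Removing a peak). *If a system exists, then the peak can be removed without creating critical points of index $m$.*

*Proof.* Choose a small ball $U$ around $c$ in which all membranes are standard. Extend each membrane to $s<0$ near $c$, and choose normal coordinates $v$ that are linear in $U$. Take compact neighborhoods $O_i$ of the discs, so small that the sets $O_i\setminus U$ are disjoint. On $O_i$ put
$$\Psi_i=\varepsilon(1+s+|x|^2)-\Lambda\big(|v|^2+\vartheta(s)\big),$$
where $\vartheta\ge0$ is nonincreasing and is positive exactly for $s<0$.

For $\varepsilon$ small and then $\Lambda$ large, we have $\Psi_i<f$ on $\partial O_i$. Also $\Psi_i(c)>f(c)$ and $\partial_s\Psi_i>0$. Switch on the $\Psi_i$.

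In $U$ all entries are in product form. So Remark 3.3 gives $j$-positivity there during the homotopy, and $(j+1)$-positivity at its end.

On $O_i\setminus U$ only $f$ and $\Psi_i$ are present. Restrict them to a slice $v=\mathrm{const}$. Up to constants and positive factors, the restrictions are $C^2$-close to $F$ and $s+|x|^2$.

A convex combination of these two model functions can only be critical where $x=0$, and its Hessian is positive in the $x$-directions. If the second function has positive weight, the term $\lambda\,ds^2$ gives the remaining direction. Otherwise we are at the nondegenerate minimum of $F$. This property is open, so for small $O_i$ we have $(j+1)$-positivity on $O_i\setminus U$ throughout. Now apply Lemma 3.2. ∎

This proof remains valid if the minimum point $e(0,1)$ is critical for $f$. We allow that in the next statement.

**Proposition 6.3.** *If $j\le2$, then a system exists after a deformation that creates only critical points of index at most $d$.*

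*Proof.* Fix $z\in Z_0$, with $f$ tame. Up to homotopy, $\{f>0\}$ is obtained from $\partial W$ by attaching cells of dimension at least $j$. So it is $(j-1)$-connected.

Take $s_0$ small, and choose a model with $b\le-s^2$ on $[0,s_0]$, the inequality being strict on $[s_0/2,s_0]$. Define $e$ by the standard formula near $D_F\cap\{s\le s_0\}$. Extend it over the rest of $\partial D_F$ as a map into $\{f>0\}$, and then over $D_F$ as a map into $W$. Since $2(j+1)<N$, we can make it an embedding that misses the other critical points.

Multiply $F$ by a nondecreasing function of $s$ that equals $1$ for $s\le s_0/2$ and a large constant for $s\ge s_0$. After rescaling $x$ this is again a model. Now $u=f\circ e-F\ge0$ near $D_F$. The inequality is strict outside the standard part, so it persists for nearby parameters.

By general position and Lemma 2.3, we find pairwise disjoint families of such discs covering $Z_0$. Cut off each $u$ away from $D_F$ and at the edge of its patch, and apply Lemma 3.4. The new critical points have index at most $j+2\le d$. Over slightly smaller patches we now have $f\circ e=F$. ∎

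## 7. Existence of membranes

From now on $j\ge3$. In this section we arrange that a membrane exists for each individual parameter.

**Definition 7.1** (Thin modification). A compact set $C$ of interior regular points is *thin* if the following holds. There is an $f$-preserving isotopy $h_\tau$, $0\le\tau<\infty$, supported in a compact set of regular points, such that $h_\tau(C)$ eventually lies in every neighborhood of a *core* $K$. A core is a finite union of smooth images of $2$-discs in the regular set.

A *thin modification* is a path of functions starting at $f$ and constant outside a thin set, whose critical points in that set have index at most $3$.

Here is the example we need. Let $f$ be tame and let $S$ be an embedded $0$- or $1$-sphere in a regular level. Attaching sets have codimension at least $j\ge3$. So after a perturbation $S$ flows up to a level above all critical values. That level is a sphere, and $S$ is unknotted in it.

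In a flow box there, create a cancelling pair whose lower critical point has attaching sphere $S$. Then lower this point along its descending disc to just above the original level [4, 16]. The support lies in the box together with a tube around the cylinder swept out by $S$. It is thin, as one sees by shrinking the box levelwise to an arc and then shrinking the tube. In this way we can perform a surgery on $S$.

**Lemma 7.2.** *If $z\in Z_0$ and $f=f_z$ is tame, then a membrane exists after finitely many thin modifications.*

*Proof.* Go through the critical values $t\le0$ in increasing order, omitting the lowest. By the surgeries just described, make the level immediately below each of them connected and simply connected.

Call a properly embedded $(j+1)$-disc in a regular sublevel set a *bowl* if it misses the critical points and $f$ restricts to it with just one critical point, a nondegenerate minimum. An isotopy of the boundary of a bowl can be realized by changing the bowl in a collar.

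Consider a critical level, with the notation of Section 2. The flow, excision and (2.2) give
$$H_i(W_+,\partial W_+)\cong H_i(W_+\setminus\{\text{critical points at level }t\},\partial W_+)\cong H_i(W_-,L\setminus A) \tag{7.3}$$
for $i\le j+1$.

**Claim 7.4.** *Suppose that bowls represent all classes in $H_{j+1}(W_-,L)$. Let $T\subset L$ be built from handles of index at most $d$. Assume that $L$ is simply connected, or that all these indices are at most $1$. Then bowls represent all classes $\xi\in H_{j+1}(W_-,L\setminus T)$.*

*Proof of the claim.* Represent the image of $\xi$ in $H_{j+1}(W_-,L)$ by a bowl $E$ with boundary $P$. Let $T'$ be the union of the handles of index less than $d$. Since $P$ has codimension $d$ in $L$, we can move it off $T'$.

In $H_{j+1}(W_-,L\setminus T')$, the difference $[E]-\xi$ comes from $H_{j+1}(L,L\setminus T')$. That group is generated by the cocores of the $(d-1)$-handles. If all indices are at most $1$, we are done. Otherwise we cancel the difference by finger moves of $P$ across these handles.

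Now $P$ is homologous in $L\setminus T'$ to a cycle in $L\setminus T$. So it has intersection number zero with the core of each $d$-handle. The manifold $L\setminus T'$ is simply connected and $j,d\ge3$. Hence the Whitney trick moves $P$ off $T$ within $L\setminus T'$. Finally $[E]=\xi$, because $H_{j+1}(L\setminus T',L\setminus T)=0$. ∎

Every class in $H_{j+1}(W_-,L\setminus A)$ comes from some neighborhood $T$ of $A$. A bowl whose boundary misses $A$ extends by the flow to $W_+$. Just above the lowest critical value, the group (7.3) vanishes, and a small bowl in a flow box represents zero. By induction, bowls therefore represent all classes at every regular level below $0$.

Now consider the level $0$. The standard half-space $\{(x,s\theta)\}$ meets $L$ in a small $j$-disc $\Delta$, which meets $A$ only in its center. Since $W$ is obtained from $W_+$ by attaching cells of dimension at most $m$, the map $H^m(W)\to H^m(W_+)$ is onto. By (7.3) and duality,
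$$H_j(W_-,L\setminus A)\cong H^m(W_+)=0 .$$
So there is a chain $\xi$ in $W_-$ whose boundary is $\Delta$ plus a chain in $L\setminus A$.

Choose $T=Y^d\times D^j$ small, with a handle decomposition in which $\Delta\cap T$ is the cocore of a $d$-handle. Let $T_0$ be the union of the other handles. Claim 7.4 represents $\xi\in H_{j+1}(W_-,L\setminus T_0)$ by a bowl. Its boundary has intersection number $\pm1$ with the core of the remaining handle. By the Whitney trick in $L\setminus T_0$, we can make it meet $T$ exactly in $\Delta\cap T$.

Extend this bowl by the flow to slightly above level $0$ and take the closure. Near $c$ we obtain the standard half-space, which is invariant under the flow. Parametrizing level by level gives a membrane. ∎

**Proposition 7.5.** *After a deformation that creates only critical points of index at most $3$, a membrane exists for every $z\in Z_0$.*

*Proof.* Define the *rank* of $f$ as the least number of successive thin modifications needed to obtain a membrane. By transport, the rank is upper semicontinuous. After making the family tame, Lemma 7.2 shows that it is bounded on $Z_0$.

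Conjugating a thin modification by an $f$-preserving isotopy changes its result only by a diffeomorphism. A small $f$-preserving isotopy moves a core off any other core, since $4<N-1$. It also moves a core off a membrane, since the pairs of points at equal levels form a set of dimension $j+2<N-1$. After shrinking, the supports are then disjoint as well.

It follows by induction on the rank that *no stage of a thin modification increases the rank*. For rank zero, move the support off a membrane. For positive rank, separate the given modification from one that lowers the rank. The two then commute, and each is a thin modification of the result of the other.

Suppose that the rank is at most $\rho$ on $Z_0$, with $\rho\ge1$. Lemma 2.3 gives families of thin modifications with disjoint cores, whose results have rank at most $\rho-1$. Shrink them until their supports are disjoint, and perform them all, cutting off at the edges of the patches. At each parameter one of them is complete, and the others do not increase the rank. So the rank is now at most $\rho-1$. Repeat until it is zero. ∎

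## 8. Multiple disjunction

We now assemble individual membranes into a system. A cube of spaces is *$a$-cartesian* if the map from its initial space to the homotopy limit of the others is $a$-connected. We use two theorems.

**Theorem 8.1** (Goodwillie–Klein [10, Thm. A]). *Let $L$ be a compact $l$-manifold. Let $Q_1,\dots,Q_r$, $r\ge2$, be compact manifolds with parts $\partial_0Q_i$ of their boundaries disjointly embedded in $\partial L$. Suppose that $Q_i$ has handle dimension at most $q_i\le l-3$ relative to $\partial_0Q_i$. Then the cube $S\mapsto\mathrm{Emb}(\bigsqcup_{i\in S}Q_i,L)$ of embeddings fixed on these parts is $\big(3-l+\sum(l-q_i-2)\big)$-cartesian.*

**Theorem 8.2** (Goodwillie [9, Thm. 2.6], special case). *Let $S\mapsto X(S)$, $S\subset I$, be a contravariant cube with $X(\emptyset)=\ast$. Suppose that for each nonempty $S$ its restriction to the subsets of $S$ is $0$-cartesian. Then $\operatorname{hocolim}_{S\ne\emptyset}X(S)$ is $(|I|-2)$-connected.*

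**Proposition 8.3.** *Suppose that $j\ge3$, the family is tame, and a membrane exists for each $z\in Z_0$. Then a system exists.*

*Proof.* The *tether* of a membrane is the arc $e(\{0\}\times[0,1])$, which descends from $c$ to the minimum. By general position, tethers can be made disjoint except at $c$. Apply Lemma 2.3 repeatedly to obtain families of membranes $e_i^0$ with disjoint tethers, such that each $z\in Z_0$ is interior to at least $q+1$ patches. Let $I(z)$ be the set of labels of these patches.

For $S\subset I(z)$, let $\mathcal E_z(S)$ be the space of tuples $(e_i)_{i\in S}$ of pairwise disjoint membranes with two properties. First, $e_i$ has the same model as $e^0_i$ and agrees with it near the tether. Second, $e_i$ meets the other tethers defined at $z$ only in $c$. Spaces of germs are understood simplicially, so a compact family is defined on a common neighborhood.

**Claim 8.4.** *For nonempty $S\subset I(z)$, the cube $S'\mapsto\mathcal E_z(S')$, $S'\subset S$, is $0$-cartesian.*

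*Proof of the claim.* For $|S|=1$ we need a nonempty space, and it suffices to push $e^0_i$ off the other tethers. Let $r=|S|\ge2$. Let $\mathcal E^t$ be the analogous cube for the parts $\{F\le t\}$ of the membranes. For very negative $t$ it consists of points.

By isotopy extension, its homotopy type changes only when $t$ passes a critical value or the lower end of a tether. Consider such a level $t$, and choose the flow tangent to the tethers crossing it and to the $e_i^0$ near them. Enlarge $A$ by the finitely many points that flow to lower ends of tethers at level $t$. Remove from $L$ small balls around the tethers. Each membrane present in $L$ now meets it in a $j$-disc $P_i$ with fixed boundary.

By (2.2), continuing the membranes up to level $t$ means choosing a path in $\mathrm{Emb}(P_{S'},L)$ that ends in $\mathrm{Emb}(P_{S'},L\setminus A)$, where $P_{S'}=\bigsqcup_{i\in S'}P_i$. Continuing further is a contractible choice, and the germ of a newly appearing membrane is prescribed. Hence, naturally in $S'$,
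$$\mathcal E^{t+\delta}(S')\simeq\mathcal E^{t-\delta}(S')\times^h_{\mathrm{Emb}(P_{S'},L)}\mathrm{Emb}(P_{S'},L\setminus A).$$
For $t=0$ the same formula holds with $\mathcal E_z(S')$ on the left, because the standard half-spaces are invariant under the flow.

By base change and induction, it suffices to show that the $(r+1)$-cube
$$\mathrm{Emb}(P_\bullet,L\setminus A)\to\mathrm{Emb}(P_\bullet,L)$$
is $0$-cartesian. If some membrane is absent from $L$, this cube is constant in one direction, hence cartesian.

Otherwise we may replace $A$ by its neighborhoods $T$ and pass to the colimit. Apply Theorem 8.1 to $P_1,\dots,P_r,T$ with $l=j+d$, and take fibers over the given embedding of $T$. The cube is $a$-cartesian with
$$a=3-l+r(d-2)+(l-d-2)=1-d+r(d-2)\ \ge\ d-3\ \ge\ 0 .\qquad∎$$

By Theorem 8.2, the space
$$Y(z)=\operatorname*{hocolim}_{\emptyset\ne S\subset I(z)}\mathcal E_z(S)=\bigcup_S\Delta^S\times|\mathcal E_z(S)|$$
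is $(q-1)$-connected. A point of it determines convex weights $t_i$ and disjoint membranes $e_i$ for those $i$ with $t_i>0$. It remains to choose such a point continuously in $z$.

For open $U\subset Z_0$, define a CW complex $Y(U)$ in the same way, using families over $U$. A compact family of tuples at $z$ extends to nearby parameters, also relative to a prescribed extension over a subcomplex. To see this, extend the embeddings and correct them along gradient lines. So $\operatorname{colim}_{U\ni z}Y(U)\simeq Y(z)$.

For $l=0,\dots,q$ we choose finitely many triples $(C,U,K)$. Here the sets $C\subset U$ are compact with interiors covering $Z_0$, and $K\subset Y(U)$ is a nonempty finite subcomplex.

At stage $l$, near a point $z$, consider the earlier triples $(C',U',K')$ with $z\in C'$. Take $U$ inside all these $U'$ and disjoint from all other earlier $C'$. After shrinking $U$, we can choose $K$ to contain the restrictions of these $K'$, together with a null-homotopy of the $(l-1)$-skeleton of their union. Then pass to a finite cover.

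Triangulate $Z_0$ so finely that each $l$-simplex lies in some $C$ of stage $l$. Map it into the corresponding $K$, by induction on $l$. Evaluating at $z$ gives continuous weights $t_i(z)$ and pairwise disjoint families $e_i(z)$ over $\{t_i>0\}$. Restrict these to compact patches, smooth them in $z$, and transport them slightly beyond $Z_0$. This is a system. ∎

*Proof of Theorem 1.1.* Apply Proposition 5.2. For each peak in turn, obtain a system from Proposition 6.3 if $j\le2$, and from Propositions 7.5 and 8.3 if $j\ge3$. Remove the peak by Proposition 6.2. Whenever necessary, restore tameness by a small perturbation away from the remaining centers, which creates no critical points of index $m$.

This shows that $\mathcal F_{m-1}\to\mathcal F_m$ is a weak equivalence for $4\le m\le N$. The theorem follows because $\mathcal F_N$ is convex. ∎

## 9. Stabilization

In this section we prove that $\sigma$ is $(n-5)$-connected. If $f\in\mathcal F_N$ is a function on a ball $\Omega\subset\mathbb R^N$, then $\sigma(\partial\Omega)$ is represented by $\{f+s^2=1\}\subset\mathbb R^{N+1}$. The choice of $f$ is contractible.

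Let $F\in\mathcal F_3$ be a function on $D^{N+1}$. Call a vector field $X$ on a regular sublevel set $\{F\le t\}$ *splitting* if $X(XF)>0$ wherever $XF=0$. This is an open condition on $(F,X)$.

The hypersurface $V=\{XF=0\}$ is then transverse to $X$. Every trajectory meets it exactly once, as one sees by following the trajectory in the direction of decreasing $F$. Put $f=F|_V$. The coordinate $s=\pm\sqrt{F-f}$ along trajectories gives a canonical identification
$$\{F\le t\}\cong\{f+s^2\le t\}\subset V\times\mathbb R. \tag{9.1}$$
The critical points of $f$ have index at most $3$, so $(V,\partial V)$ is $(N-4)$-connected. The level $\{F=t\}$ is the double of $V$. Hence the inclusion of $\partial V$ into this level is also $(N-4)$-connected.

**Proposition 9.2.** *If $F$ is tame, then its space of splitting fields is $(N-7)$-connected.*

*Proof.* We induct over the critical levels, using (2.1) with $y\in\mathbb R^3$.

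At a critical point $c$, the vectors on which the Hessian is positive form a space homotopy equivalent to a sphere of dimension at least $N-3$. So a family of splitting fields with at most $N-7$ parameters is homotopic near $c$ to $\partial_{x_1}$, through fields $X_\tau$ with $\nabla^2F(X_\tau,X_\tau)>0$.

Replace $\tau$ by $\tau\chi(p)$, where $\chi$ is a logarithmic cutoff with small support, equal to $1$ near $c$, and with $|p-c|\,|d\chi|$ small. Since $|dF|\le C|p-c|$, the fields remain splitting. It therefore suffices to treat fields equal to $\partial_{x_1}$ near the critical points of the current level.

Away from critical points, the region $\{XF\ge0\}$ has boundary transverse to the levels. Conversely, the splitting fields inducing a given such region form a nonempty convex set. By (2.2), extending a field from $W_-$ to $W_+$ thus amounts, up to contractible choices, to isotoping a region in $L$ until it agrees with $\{x_1\ge0\}$ near $A$.

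Let $T$ run through small neighborhoods of $A$ in $L\cap\{x_1=0\}$, of handle dimension at most $2$. By isotopy extension, the space of these isotopies is the colimit of homotopy fibers of
$$\mathrm{Emb}(T,\partial V)\to\mathrm{Emb}(T\times[-1,1],L). \tag{9.3}$$

By general position, the inclusions of these two spaces into the corresponding spaces of immersions are $(N-6)$-connected and $(N-5)$-connected, respectively. The map from the frame bundle of $\partial V$ to that of $L$ is $(N-4)$-connected. By the Smale–Hirsch theorem, the map of immersion spaces is then $(N-6)$-connected. So (9.3) is $(N-6)$-connected, and its homotopy fibers are $(N-7)$-connected. This completes the induction. ∎

*Proof of Theorem 1.2.* Let $q\le N-6=n-5$. Consider balls $\Omega_z\subset\mathbb R^N$ for $z\in\partial Z$, and a family of balls $W_z\subset\mathbb R^{N+1}$ over $Z$ extending their stabilizations.

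By Theorem 1.1 in dimensions $N$ and $N+1$, we may use tame functions $f_z\in\mathcal F_3$ on $\Omega_z$, and extend $f_z+s^2$ to tame functions $F_z\in\mathcal F_3$ on $W_z$. By Proposition 9.2 and Lemma 2.4, the field $\partial_s$ extends to a family of splitting fields over $Z$.

Now (9.1) exhibits $W_z$ as the stabilization of a family $V_z$ extending $\Omega_z$. Each $V_z$ is contractible with simply connected boundary, so it is a ball. The map
$$\mathrm{Emb}(V_z,\mathbb R^N)\to\mathrm{Emb}(W_z,\mathbb R^{N+1})$$
is equivalent to $O(N)\to O(N+1)$, which is $(N-1)$-connected. So the embeddings of $W_z$ can be deformed, relative to $\partial Z$, to stabilized embeddings of $V_z$. Thus $\sigma$ is $(n-5)$-connected.

For $i\le n-6$ it follows that $\pi_i(\mathcal M_n)\cong\pi_i(\mathcal M_{n'})$ for all $n'\ge n$. For large $n'$ this group is $\pi_{i+1}\mathrm{Wh}^{\mathrm{Diff}}(\ast)$ by [12, 21]. The assertion about $k$-convex spheres follows from the main theorem, which we prove next. ∎

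## 10. Proof of the main theorem

*Proof of the main theorem.* Consider a map $(Z,\partial Z)\to(\mathcal M_n,\mathcal M_n^{k\text{-conv}})$. The enclosed domains are smooth balls and $Z$ is contractible, so they are the images of a family of embeddings $e_z:W\to\mathbb R^N$.

For $z\in\partial Z$, let $\rho_z$ be the signed distance to the sphere, negative inside. It is $k$-convex on a collar $\{-2\delta\le\rho_z\le0\}$ of uniform width. For $\varepsilon$ and $\eta$ sufficiently small, Lemma 3.2 shows that
$$1+\max\nolimits_\eta\big(\rho_z,\ \varepsilon|x|^2-\delta\big)$$
is smooth and $k$-convex on the whole ball. Its pullback $f_z$ to $W$ lies in $\mathcal F_{k-1}$, and $e_z\in\mathcal G(f_z)$.

Since $k-1\ge3$, Theorem 1.1 extends $f_z$ to a family in $\mathcal F_{k-1}$ over all of $Z$. Perturb it to be tame. The condition $e\in\mathcal G(f)$ is open in $(f,e)$, so it still holds over $\partial Z$.

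Let $E$ be the space of pairs consisting of a point $z\in Z$ and a path of embeddings from $e_z$ to an element of $\mathcal G(f_z)$. It is open in a path fibration over $Z$, and its fibers are weakly contractible by Theorem 4.1. By Lemma 2.4, the constant paths over $\partial Z$ extend over $Z$.

Following these paths deforms our family, relative to $\partial Z$, into embeddings for which $f_z$ is $k$-convex. In particular, their boundary spheres are $k$-convex. Since $q$ was arbitrary, $\mathcal M_n^{k\text{-conv}}\to\mathcal M_n$ is a weak homotopy equivalence. ∎
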